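\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mc}{M_{\mathrm{crit}}}

\begin{document}
\title[The sharp threshold for gradient estimates]{The Sharp Threshold for Interior Gradient Estimates for the Subcritical Special Lagrangian Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge3$ and every subcritical phase $\Theta$, we find the exact size $H(n,\Theta)$ of the small-scale oscillation at which interior estimates fail for the special Lagrangian equation. Below $H$, viscosity solutions satisfy an interior gradient estimate. Above $H$, even bounded real-analytic solutions have no common modulus of continuity. We also prove that every continuous viscosity solution is locally Lipschitz, which is optimal. Finally, we determine the critical value of $\osc_{B_1}u$ in several ranges of phases, including $|\Theta|\le\pi/2$ in all dimensions.
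\end{abstract}

\maketitle

\section{Introduction}

For a real symmetric matrix $A$ of any size, let $F(A)=\sum_j\arctan\lambda_j(A)$. By Harvey--Lawson \cite{HL}, the gradient graph of a smooth function $u$ on a domain in $\R^n$ is volume minimizing when $u$ solves the special Lagrangian equation
\begin{equation}\label{eq:SL}
F(D^2u)=\Theta.
\end{equation}
We study the \textit{subcritical} phases $|\Theta|<(n-2)\pi/2$. Fan--Li--Wang \cite{FLW} showed that, for these phases, a bounded sequence of solutions can develop jumps. We show that the gradient can blow up in no other way, and we compute the smallest possible jump.

We write $[u]_{C^\alpha}$ for the H\"older seminorm, and $\Lip u$ when $\alpha=1$. For functions on $B_1$, define
\[
\omega_u(\delta)=\sup_{\substack{x,y\in B_1\\|x-y|\le\delta}}|u(x)-u(y)|,
\qquad
J(\{u_j\})=\lim_{\delta\to0}\limsup_{j\to\infty}\omega_{u_j}(\delta).
\]
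We call $J$ the \textit{jump} of the sequence. It is at most $\sup_j\osc_{B_1}u_j$. Set
\[
\eta=\frac{(n-2)\pi}{2}-|\Theta|,\qquad
\mathcal I=\Big\{k\in\N:\ 1+\frac\eta\pi<k\le n-1\Big\},
\]
and
\begin{equation}\label{eq:H}
a_k=\cot\frac\eta k,\qquad b_k=\cot\frac{\eta+\pi}{k},\qquad
H=H(n,\Theta)=\min_{k\in\mathcal I}\frac{a_k-b_k}{2}.
\end{equation}
Note that $n-1\in\mathcal I$. For example, $H(3,\Theta)=\sec\Theta$ and $H(n,0)=\tan\frac{\pi}{2(n-1)}$.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $|\Theta|<(n-2)\pi/2$.
\begin{enumerate}[\rm(i)]
\item Let $0\le h<H$ and $0<r<1-\sqrt{h/H}$. If $u$ is a continuous viscosity solution of \eqref{eq:SL} in $B_1$ and $\omega_u(\delta)\le h$ for some $\delta\in(0,1]$, then
\[
\Lip_{B_r}u\le\frac{C(n,\Theta,h,r)}{\delta}.
\]
In particular, a sequence of solutions with jump less than $H$ is eventually uniformly Lipschitz near the origin.
\item For every $\eps>0$, there is a uniformly bounded sequence of real-analytic solutions $u_j$ of \eqref{eq:SL} on $\overline B_1$ such that
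\[
J(\{u_j\})\le H+\eps,\qquad\text{but}\qquad [u_j]_{C^\alpha(B_r)}\longrightarrow\infty
\]
for all $\alpha\in(0,1]$ and $r\in(0,1)$. The sequence has no common modulus of continuity on any $B_r$. If the minimum in \eqref{eq:H} is attained at $k=n-1$, as it is when $|\Theta|\le\pi/2$, one can take $\eps=0$.
\end{enumerate}
\end{theorem}

A single continuous function has no jump. Hence the failure of estimates does not lead to non-Lipschitz solutions, even for variable phases.

\begin{theorem}\label{thm:lip}
Let $\Omega\subset\R^n$ be open, $n\ge2$, and let $u\in C(\Omega)$ satisfy $\Theta_1\le F(D^2u)\le\Theta_2$ in the viscosity sense, where $\Theta_2-\Theta_1<\pi$. Then $u$ is locally Lipschitz. In particular, every continuous viscosity solution of \eqref{eq:SL}, or of $F(D^2u)=\Theta(x)$ with $\Theta$ continuous, is locally Lipschitz.
\end{theorem}

The constant $\pi$ is sharp, because every continuous function of $x_1$ alone satisfies $-\pi/2\le F(D^2u)\le\pi/2$.

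Our last result concerns the full oscillation. Following Li--Wei \cite{LW}, let $\Mc(n,\Theta)$ be the supremum of those $M$ for which the continuous viscosity solutions with $\osc_{B_1}u\le M$ are uniformly Lipschitz on some ball $B_\rho$.

\begin{theorem}\label{thm:osc}
Let $n\ge3$, $|\Theta|<(n-2)\pi/2$, and $A=\tan(|\Theta|/n)$. Then
\begin{equation}\label{eq:Mbounds}
\max\Big\{H,\frac A2\Big\}\le\Mc\le\min_{k\in\mathcal I}\frac{\max\{a_k,A\}+\max\{-b_k,0\}}{2}.
\end{equation}
For every $M$ larger than the right-hand side, the solutions with $\osc_{B_1}u\le M$ have no common modulus of continuity on any $B_r$. The two bounds coincide in the following cases.
\begin{enumerate}[\rm(a)]
\item If $|\Theta|\le\pi/2$, then
\[
\Mc=H=\frac12\Big(\tan\frac{\pi/2+\Theta}{n-1}+\tan\frac{\pi/2-\Theta}{n-1}\Big).
\]
\item If $n\ge12$ and $\frac{3\pi}2\le|\Theta|\le\frac{(n-2)\pi}2-\frac{3\pi}{n-3}$, then $\Mc=\frac12\tan\frac{|\Theta|}n$.
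\item If $\eta\le\min\{\frac\pi4,\frac{2\pi}{n-2}\}$, then $\Mc=H=1/\sin\eta$.
\end{enumerate}
\end{theorem}

No solution has oscillation less than $A/2$. In case (b), therefore, estimates fail arbitrarily close to the least oscillation that a solution can have.

For $|\Theta|\ge(n-2)\pi/2$, the gradient estimate is due to Warren--Yuan \cite{WY10}, and Wang--Yuan \cite{WY14} proved Hessian estimates in all dimensions. At subcritical phases, Nadirashvili--Vl\u{a}du\c{t} \cite{NV10} and Wang--Yuan \cite{WY13} found singular $C^{1,\alpha}$ solutions. Mooney--Savin \cite{MS24} constructed a Lipschitz solution which is not $C^1$, and Mooney--Shankar \cite{MS25} did so for every subcritical phase. Together with these examples, Theorem~\ref{thm:lip} shows that Lipschitz is the optimal interior regularity of continuous viscosity solutions, a question left open in \cite{FLW}.

The closest earlier results are those of \cite{FLW} and \cite{LW}. The examples in \cite{FLW} are three-dimensional helicoidal solutions plus quadratic terms. Their jump is at least $1$ in every dimension, whereas $H(n,0)\sim\pi/(2n)$. Li--Wei \cite{LW} proved $\Mc(3,\Theta)=\sec\Theta$ by a two-point maximum principle and identities special to $3\times3$ matrices. They asked for $\Mc$ when $n\ge4$. They also predicted an estimate below $\tan\frac{\pi}{2(n-1)}$ at $\Theta=0$, leaving its sharpness open. Theorem~\ref{thm:osc}(a) proves both the prediction and its sharpness.

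Theorem~\ref{thm:main} covers all subcritical phases, but outside cases (a)--(c) we claim only the bounds \eqref{eq:Mbounds} for $\Mc$. We do not claim that the examples in Theorem~\ref{thm:main} are entire, or that those in Theorem~\ref{thm:osc} are smooth.

The estimate is proved by the doubling method of Ishii--Lions \cite{IL}, with a two-point function of the type used in \cite{LW}. See Li--Nguyen--Wang \cite{LNW} for Lipschitz regularity of continuous solutions of other degenerate equations. The new observation is that, at a two-point maximum, concavity in one direction lowers the phase by almost $\pi$. The quadratic cutoff must recover this loss in the other $n-1$ directions, and $H$ is the least coefficient that can do so. For the analytic examples, we start from a solution in a thin slab, obtained by evolving paraboloids as in Joyce \cite{Joyce}. It passes from one extremal quadratic form to the other. We continue it beyond the slab by the partial Legendre transform of a nearly harmonic function, a device that also appears in \cite{MS25}. The gluing error is smaller than every power of the ellipticity ratio's reciprocal, so it can be removed by a contraction argument.

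\section{Proof of Theorem \ref{thm:main}(i) and Theorem \ref{thm:lip}}

We first prove the matrix inequality behind the estimate. We then reduce the estimate to a finite-dimensional problem and solve that problem.

\begin{lemma}\label{lem:drop}
Let $K\ge1$, let $e\in\R^n$ be a unit vector, and let $X,Y$ be symmetric matrices such that
\begin{equation}\label{eq:XY}
\langle X\xi,\xi\rangle\le\langle Y(\xi+te),\xi+te\rangle-Kt^2
\qquad\text{for all }\xi\in\R^n,\ t\in\R.
\end{equation}
Then $\lambda_{\min}(X)\le-K$ and $F(X)\le F(Y)-\pi+2/K$.
\end{lemma}

\begin{proof}
Taking $\xi=e$ and $t=-1$ gives the first claim. Taking $\xi=0$ gives $\beta:=\langle Ye,e\rangle\ge K$. After replacing $Y$ by $Y+\eps I$ and letting $\eps\to0$, we may assume $\beta>K$. Minimizing in $t$, we get $X\le Y_{s_0}$, where
\[
Y_s=Y-s(Ye)(Ye)^T,\qquad s_0=\frac1{\beta-K}.
\]
Work in an orthonormal eigenbasis of $Y$, with eigenvalues $y_j$, and set
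\[
p=\sum_j\frac{e_j^2y_j^2}{1+y_j^2}\in(0,1),\qquad
m=\sum_j\frac{e_j^2y_j}{1+y_j^2}\in\Big[-\frac12,\frac12\Big].
\]
The determinant formula for a rank-one perturbation gives
\[
\frac{\det(I+iY_s)}{\det(I+iY)}=1-is\sum_j\frac{e_j^2y_j^2}{1+iy_j}=1-s(\beta-m)-isp.
\]
The function $F(Y_s)-F(Y)$ is a continuous argument of this number and vanishes at $s=0$. For $s>0$ the number lies in the open lower half-plane, and at $s=s_0$ it equals $-s_0(K-m+ip)$. Hence
\[
F(X)-F(Y)\le F(Y_{s_0})-F(Y)=-\pi+\arctan\frac p{K-m}\le-\pi+\frac2K.\qedhere
\]
\end{proof}

Given $\Theta_1,\Theta_2\in\R$ and $c\ge0$, consider the following system for $\mu\in[-\infty,\infty]^{n-1}$:
\begin{equation}\label{eq:system}
\sum_{j=1}^{n-1}\arctan\mu_j\le\Theta_2-\frac\pi2,\qquad
\sum_{j=1}^{n-1}\arctan(\mu_j+2c)\ge\Theta_1+\frac\pi2.
\end{equation}

\begin{proposition}\label{prop:twopoint}
Suppose that $c>0$ and \eqref{eq:system} has no solution. Then there is $K=K(n,c,\Theta_1,\Theta_2)$ with the following property. Let $u\in C(\overline B_{R+\delta}(x_0))$ satisfy $\Theta_1\le F(D^2u)\le\Theta_2$ in the viscosity sense, and assume that
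\[
|u(x)-u(y)|\le h\le cR^2\qquad\text{whenever }|x-y|\le\delta.
\]
Then
\[
u(x_0)-u(y)\le\Big(\frac h\delta+\frac{K\delta}2\Big)|x_0-y|\qquad\text{for }|y-x_0|\le\delta.
\]
\end{proposition}

\begin{proof}
By compactness, there is $\gamma>0$ such that \eqref{eq:system} still has no solution when $(\Theta_1,\Theta_2)$ is replaced by $(\Theta_1-\gamma,\Theta_2+\gamma)$. Choose $K\ge1$ with $2/K\le\gamma/2$ and $\arctan(K-2c)\ge\pi/2-\gamma/2$. Set
\[
\varphi(t)=\Big(\frac h\delta+\frac{K\delta}2\Big)t-\frac K2t^2,\qquad
\Psi(x,y)=\varphi(|x-y|)+c|x-x_0|^2.
\]
It suffices to prove that $u(x)-u(y)\le\Psi(x,y)$ for $|x-x_0|\le R$ and $|x-y|\le\delta$.

Since $\varphi\ge0$ on $[0,\delta]$ and $\varphi(\delta)=h$, this holds if $x=y$, if $|x-y|=\delta$, or if $|x-x_0|=R$. If it fails elsewhere, then $u(x)-u(y)-\Psi(x,y)$ has an interior maximum at a point with $x\ne y$. Let $\eps=\gamma/(2n)$. The theorem of sums \cite[Theorem 3.2]{CIL} gives matrices $X'$ and $Y'$, in the closed second-order superjet of $u$ at $x$ and the closed subjet at $y$, such that
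\[
\diag(X',-Y')\le D^2\Psi(x,y)+\eps I.
\]
In particular, $F(X')\ge\Theta_1$ and $F(Y')\le\Theta_2$.

Let $e=(x-y)/|x-y|$. The quadratic form $D^2\Psi$ takes the value $-Kt^2+2c|\xi|^2$ at $(\xi,\xi+te)$. Therefore $X=X'-(2c+\eps)I$ and $Y=Y'+\eps I$ satisfy \eqref{eq:XY}. Moreover,
\[
F(Y)\le\Theta_2+\frac\gamma2,\qquad F(X+2cI)\ge\Theta_1-\frac\gamma2.
\]
Let $\mu_0$ be the least eigenvalue of $X$, and let $\mu_1,\dots,\mu_{n-1}$ be the others. By Lemma~\ref{lem:drop}, $\mu_0\le-K$ and
\begin{align*}
\sum_{j\ge1}\arctan\mu_j&\le F(X)+\frac\pi2\le\Theta_2+\gamma-\frac\pi2,\\
\sum_{j\ge1}\arctan(\mu_j+2c)&\ge F(X+2cI)+\arctan(K-2c)\ge\Theta_1-\gamma+\frac\pi2.
\end{align*}
This contradicts the choice of $\gamma$.
\end{proof}

For $k\in\mathcal I$, let $\bar m_k=\frac1k\big(|\Theta|-(n-1-k)\frac\pi2\big)$. Then
\[
\bar m_k+\frac\pi{2k}=\frac\pi2-\frac\eta k,\qquad
\bar m_k-\frac\pi{2k}=\frac\pi2-\frac{\eta+\pi}k.
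\]
Thus an integer $k\le n-1$ with $k\geq 2$ lies in $\mathcal I$ exactly when the same expression $\bar m_k$ satisfies $|\bar m_k|+\frac\pi{2k}<\frac\pi2$. For $k\in\mathcal I$ we have
\begin{equation}\label{eq:Hk}
H_k:=\frac{a_k-b_k}2=\frac{\sin(\pi/k)}{\cos(\pi/k)+\cos2\bar m_k}
=\frac{\sin(\pi/k)}{2\sin\frac\eta k\,\sin\frac{\eta+\pi}k}.
\end{equation}

\begin{lemma}\label{lem:opt}
If $\Theta_1=\Theta_2=\Theta$ is subcritical and $c<H$, then \eqref{eq:system} has no solution.
\end{lemma}

\begin{proof}
The substitution $\mu_j\mapsto-\mu_j-2c$ allows us to assume $\Theta\ge0$. Suppose that \eqref{eq:system} is solvable for some $c$. By compactness there is a least such $c$, and it is positive. We show that $c\ge H$.

Write $\arctan\mu=m-d/2$ and $\arctan(\mu+2c)=m+d/2$. As $\mu$ increases through $[-\infty,\infty]$, the number $m$ increases through $[-\pi/2,\pi/2]$. For finite $\mu$,
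\begin{equation}\label{eq:cd}
c=\frac{\sin d}{\cos d+\cos2m}.
\end{equation}
Put $\beta=\arctan c$. Since $0\le d\le2\beta$, it follows that
\[
d=d(m)=\beta+\arcsin(\sin\beta\cos2m),
\]
and this also holds at $m=\pm\pi/2$, where $d=0$.

A solution of \eqref{eq:system} has $\sum d(m_j)\ge\pi$, so at least two of its entries are finite. Neither inequality in \eqref{eq:system} can be strict. Indeed, if the second is strict, we can decrease $c$. If the first is strict, we can make the second strict by slightly increasing a finite entry. Consequently
\[
\max\Big\{\sum_jd(m_j):\ \sum_jm_j=\Theta,\ |m_j|\le\frac\pi2\Big\}=\pi,
\]
because a larger value would give a solution with strict inequalities.

Choose a maximizer with the least number $k$ of entries in $(-\pi/2,\pi/2)$. Then $k\ge2$, and any two of these entries satisfy $d'(m_i)=d'(m_j)$. Since
\[
d'(m)=-\frac{2\sin\beta\,\sin2m}{\sqrt{\cos^2\beta+\sin^2\beta\,\sin^22m}},
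\]
we get $\sin2m_i=\sin2m_j$. Hence $m_i=m_j$ or $m_i+m_j=\pm\pi/2$. In the second case $d(m_i)+d(m_j)=2\beta$, so replacing the pair by $(0,\pm\pi/2)$ gives a maximizer with smaller $k$. Thus the $k$ interior entries have a common value $m$, and $d(m)=\pi/k$.

The remaining entries have the same sign, since replacing $(\pi/2,-\pi/2)$ by $(0,0)$ would increase the sum. Therefore $km=\Theta\mp(n-1-k)\pi/2$, and so $|m|\ge|\bar m_k|$. Since $|m|+\frac\pi{2k}<\frac\pi2$, we have $k\in\mathcal I$. Comparing \eqref{eq:cd} with \eqref{eq:Hk} gives $c\ge H_k\ge H$.
\end{proof}

\begin{lemma}\label{lem:values}
If $|\Theta|\le\pi/2$, then $H=H_{n-1}$. If $\eta\le\pi/4$, then $H=H_2=1/\sin\eta$.
\end{lemma}

\begin{proof}
For the first claim, we may assume $N=n-1\ge3$. Put $x=\pi/(2N)$. By convexity, $\tan x\le\sqrt3/N$, so $\tan^2x\le1/N$. Since $|\bar m_N|\le x$, formula \eqref{eq:Hk} gives, for $k<N$,
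\[
H_N\le\frac{\tan2x}2=\frac{\tan x}{1-\tan^2x}\le\frac N{N-1}\tan x\le\tan\frac\pi{2k}\le H_k.
\]
If $\eta\le\pi/4$, then $2\in\mathcal I$ and $H_2=1/\sin\eta$. For $k\ge3$ we have $\sin\frac{\eta+\pi}k\le\frac54\sin\frac\pi k$, and hence $H_k\ge\frac{2k}{5\eta}\ge\frac6{5\eta}>H_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(i)}]
Choose $0<c<H$ and $0<R<1-r$ with $cR^2\ge h$, and set $\delta'=\delta(1-r-R)/2$. By Lemma~\ref{lem:opt}, Proposition~\ref{prop:twopoint} applies at every $x_0\in B_r$, with $\delta'$ in place of $\delta$. Since $B_r$ is convex,
\[
\Lip_{B_r}u\le\frac h{\delta'}+\frac{K\delta'}2\le\frac C\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
Since $\arctan(\mu+2c)-\arctan\mu\le2c$, the system \eqref{eq:system} has no solution if $2(n-1)c<\pi-(\Theta_2-\Theta_1)$. Fix such a $c>0$ and a ball $\overline B_{3R}\subset\Omega$. By uniform continuity, there is $\delta\in(0,R)$ such that $|u(x)-u(y)|\le cR^2$ for $x,y\in\overline B_{3R}$ with $|x-y|\le\delta$. Proposition~\ref{prop:twopoint}, applied at each point of $B_R$, shows that $u$ is Lipschitz there. The last assertion follows because a continuous phase has oscillation less than $\pi$ on small balls.
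\end{proof}

\section{Proof of Theorem \ref{thm:main}(ii)}

We first construct examples in $\R^{k+1}$, with coordinates $(q,z)\in\R^k\times\R$. Fix $k\ge2$ and $|\theta|<(k-1)\pi/2$, and set
\[
a_\pm=\tan\frac{\theta\pm\pi/2}k.
\]
Until Proposition~\ref{prop:examples}, we assume $k\ge3$. Let $\psi(t)$ solve
\[
\psi'=\nu:=(\cos\psi)^{2/k},\qquad\psi(0)=0.
\]
Since $k\ge3$, the function $\psi$ maps a bounded interval $(-T,T)$ onto $(-\pi/2,\pi/2)$. Define
\[
\phi=\frac{\theta+\psi}k,\qquad P=\tan\phi,\qquad R(t)=\frac k2\int_0^t\Big(1-\frac1\nu\Big).
\]
Thus $P$ increases from $a_-$ to $a_+$.

\begin{lemma}\label{lem:layer}
The function $W(q,t)=\frac12P(t)|q|^2+R(t)$ solves $F(D^2W)=\theta$ in $\R^k\times(-T,T)$.
\end{lemma}

\begin{proof}
From $\nu'=-\frac2k\nu^2\tan\psi$ we get $R''=-\tan\psi$ and $\phi''=-2(\phi')^2\tan\psi$. Taking a Schur complement,
\begin{align*}
\det(I+iD^2W)&=(1+iP)^k\Big[1+iR''+\Big(\frac i2P''+\frac{(P')^2}{1+iP}\Big)|q|^2\Big]\\
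&=(1+iP)^k(1-i\tan\psi)\big[1+(1+P^2)(\phi')^2|q|^2\big].
\end{align*}
Hence $F(D^2W)\equiv k\phi-\psi=\theta$ modulo $2\pi$. Equality holds at $q=0$, and so everywhere by continuity.
\end{proof}

Let $K$ be a large integer, $S=\sqrt K$, and $\kappa=(KS)^{-k/2}$. In this section $c,C,N$ denote positive constants independent of $K$, which may change from line to line. The notation $o(1)$ refers to uniform convergence as $K\to\infty$. The function
\begin{equation}\label{eq:U}
U(q,z)=\frac12P(Kz)|q|^2+K^{-2}R(Kz)+Sz
\end{equation}
solves $F(D^2U)=\theta$ in the slab $|z|<T/K$.

To continue $U$ beyond this slab, we use the partial Legendre transform. If $v(q,\sigma)$ satisfies $v_{\sigma\sigma}>0$, set $z=v_\sigma$ and $u(q,z)=v-\sigma z$. Then $D_qu=D_qv$, $u_z=-\sigma$, and
\begin{equation}\label{eq:leg}
u_{zz}=-\frac1{v_{\sigma\sigma}},\qquad
u_{qz}=\frac{v_{q\sigma}}{v_{\sigma\sigma}},\qquad
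D_q^2u=D_q^2v-\frac{v_{q\sigma}v_{q\sigma}^T}{v_{\sigma\sigma}}.
\end{equation}
Since $z+iu_z=-i(\sigma+iv_\sigma)$, we have $\det(I+iD^2u)=-i\det(I+iD^2v)/v_{\sigma\sigma}$. Therefore
\begin{equation}\label{eq:legphase}
F(D^2u)=F(D^2v)-\frac\pi2.
\end{equation}
Indeed, \eqref{eq:legphase} holds modulo $2\pi$, it holds exactly for diagonal Hessians, and the set of Hessians with $v_{\sigma\sigma}>0$ is connected. Let $A_0=\diag(a_+I_k,0)$.

\begin{lemma}\label{lem:end}
For large $K$, there is a smooth function $Z(q,\sigma)\in(0,T/K)$ on $\{|q|\le3,\ |\sigma|\le3S/4\}$ with $U_z(q,Z)=-\sigma$. The function $V=U(q,Z)+\sigma Z$ satisfies $V_\sigma=Z$ and
\[
\|D^2V-A_0\|_{C^1}=o(1),\qquad V_{\sigma\sigma}\ge c\kappa,\qquad F(D^2V)=\theta+\frac\pi2.
\]
Moreover, $P(KZ)=a_++o(1)$, and for $0\le z\le Z(q,\sigma)$,
\begin{equation}\label{eq:inner}
\nu(Kz)\ge\frac c{KS},\qquad U(q,z)=\frac12P(Kz)|q|^2+o(1).
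\end{equation}
\end{lemma}

\begin{proof}
For $t=Kz>0$ we use $\nu$ as a parameter. We have $\psi=\arccos\nu^{k/2}$ and
\begin{equation}\label{eq:dtdnu}
\frac{dt}{d\nu}=-\frac k2\nu^{k/2-2}(1-\nu^k)^{-1/2}.
\end{equation}
Write $\nu=\tilde\nu/(KS)$ and $\sigma=S\tau$. Then $P$ is a fixed smooth function of $\kappa\tilde\nu^{k/2}$, equal to $a_+$ at zero. The equation $U_z+\sigma=0$ becomes
\[
1+\tau-\frac k{2\tilde\nu}+\frac k{2KS}+\frac{\tilde\nu(1+P^2)|q|^2}{2kS^2}=0.
\]
The last two terms tend to zero in $C^\infty$ on compact subsets of $\{\tilde\nu>0\}$. By the implicit function theorem, there is a solution $\tilde\nu(q,\tau)$ on $\{|q|\le3,\ |\tau|\le3/4\}$ which converges in $C^\infty$ to $k/(2+2\tau)$. This defines $Z=t/K$.

We have $D_qV=Pq$ and $V_\sigma=Z$. In every $C^m$ norm with respect to $(q,\tau)$, we have $P-a_+=O(\kappa)$ and, by \eqref{eq:dtdnu}, $T/K-Z=O(S\kappa)$. This gives the bound for $D^2V-A_0$. Also
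\[
V_{\sigma\sigma}=\frac1K\,\frac{dt}{d\nu}\,\frac{\tilde\nu_\tau}{KS^2}\ge c\kappa,
\]
and the equation for $V$ follows from \eqref{eq:legphase}. Finally, $\nu$ is decreasing for $t>0$, which gives the first part of \eqref{eq:inner}. Hence $|R(Kz)|\le CKS$, and the last two terms in \eqref{eq:U} are $O(S/K)$.
\end{proof}

\begin{lemma}\label{lem:approx}
There is $\rho>0$ such that, for every large $K$, some $\bar u\in C^{2,1/2}(\overline B_{3\rho})$ has the following properties.
\begin{enumerate}[\rm(a)]
\item $\|D^2\bar u\|_{C^{1/2}}\le K^N$ and $\|F(D^2\bar u)-\theta\|_{C^{1/2}}\le e^{-cS}$.
\item $\bar u=\frac12\bar P|q|^2+O(|z|^{1/2})+o(1)$, where $\bar P=\bar P(q,z)\in[a_-,a_+]$, and $\bar P=a_\pm$ for $\pm z\ge T/K$.
\item For each $s>0$ and $K\ge2T/s$, we have $|D\bar u|\le C(s)$ on $\{|z|\ge s\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a correction of $V$.} On the cylinder $\mathcal C=\{|q|<3\}\times\R$, consider the linearization of $F$ at $A_0$,
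\[
L=(1+a_+^2)^{-1}\Delta_q+\partial_\sigma^2.
\]
Let $\lambda=\frac16(1+a_+^2)^{-1/2}$ and $\|f\|_m=\|e^{-\lambda\sigma}f\|_{C^{m,1/2}(\overline{\mathcal C})}$. The functions
\[
g=e^{\lambda\sigma}\cos(q_1/6),\qquad g_1=e^{\lambda\sigma}\cos(q_1/3)
\]
are comparable to $e^{\lambda\sigma}$ on $\mathcal C$, and they satisfy $Lg=0$ and $Lg_1=-3\lambda^2g_1$.

For $f\in C^{1/2}(\overline{\mathcal C})$ with bounded support, let $Gf\in H_0^1(\mathcal C)$ solve $LGf=f$. It is the limit of the solutions with zero boundary values on finite cylinders. Comparing these with $g_1$ gives $|Gf|\le C\|f\|_0e^{\lambda\sigma}$. The Schauder estimates on cylinders of unit length then give $\|Gf\|_2\le C\|f\|_0$, with $C$ independent of the support.

Take a cutoff $\chi(\sigma)$, equal to $1$ on $[-S/2,0]$, supported in $[-S/2-1,1]$, and with uniformly bounded derivative. Set
\[
\mathcal N(w)=\chi\,\big[F(D^2V+D^2w)-F(D^2V)-Lw\big].
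\]
The weight $e^{\lambda\sigma}$ is bounded on the support of $\chi$. Hence Lemma~\ref{lem:end} gives, for $\|w\|_2,\|\tilde w\|_2\le1$,
\[
\|\mathcal N(w)-\mathcal N(\tilde w)\|_0\le C\big(\|w\|_2+\|\tilde w\|_2+o(1)\big)\|w-\tilde w\|_2.
\]
Fix a small $\eps>0$. Since $\mathcal N(0)=0$, for large $K$ the map $w\mapsto\eps g-G\mathcal N(w)$ is a contraction of $\{\|w-\eps g\|_2\le\eps^{3/2}\}$ into itself. Its fixed point satisfies
\begin{equation}\label{eq:w}
\|w\|_2\le C,\qquad w_\sigma\ge ce^{\lambda\sigma},\qquad w_{\sigma\sigma}\ge ce^{\lambda\sigma},
\end{equation}
and $F(D^2V+D^2w)=\theta+\pi/2$ for $-S/2\le\sigma\le0$.

\emph{Step 2: gluing.} Let $\zeta(\sigma)$ be a translate of a fixed smooth function, with $\zeta=0$ for $\sigma\le-S/2$ and $\zeta=1$ for $\sigma\ge1-S/2$. Define
\[
v=V+\zeta w\qquad\text{for }|q|<3,\quad-S/2-1\le\sigma\le0.
\]
Since $e^{-\lambda S/2}=o(\kappa)$, we have
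\begin{equation}\label{eq:v}
v_{\sigma\sigma}\ge c\kappa,\qquad\|D^2v\|_{C^{1/2}}\le C,\qquad
\Big\|F(D^2v)-\theta-\frac\pi2\Big\|_{C^{1/2}}\le Ce^{-\lambda S/2}.
\end{equation}
Let $\bar u=v-\sigma z$, where $z=v_\sigma$. This defines $\bar u$ for
\[
Z(q,-S/2-1)\le z\le v_\sigma(q,0),
\]
and $v_\sigma(q,0)\ge c$ by \eqref{eq:w}. For $z\le Z(q,-S/2)$ the function $\bar u$ agrees with $U$, so we extend it by $U$ down to $z=0$.

The function $-U(q,-z)$ is the function \eqref{eq:U} for the phase $-\theta$. Applying the same construction to it defines $\bar u$ for $z\le0$. Thus $\bar u$ is defined on a ball $\overline B_{3\rho}$ with $\rho$ independent of $K$.

\emph{Step 3: estimates.} By symmetry, we consider $z\ge0$. Where $\bar u=U$, the derivatives of $P$ and $R$ of order at most three are bounded by powers of $1/\nu$, and hence of $K$ by \eqref{eq:inner}. In the other region, \eqref{eq:v} shows that $(q,z)\mapsto(q,\sigma)$ is Lipschitz with constant $C/\kappa$. Now (a) follows from \eqref{eq:leg}, \eqref{eq:legphase} and \eqref{eq:v}, because $\kappa$ is a power of $K$ and $K^N=e^{o(S)}$.

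Where $\bar u=U$, property (b) follows from \eqref{eq:inner}. In the other region,
\[
\bar u=U(q,Z)+\zeta w-\sigma(\zeta w)_\sigma=\frac{a_+}2|q|^2+o(1)+O(e^{\lambda\sigma/2}).
\]
If $\zeta=1$, then $z\ge w_\sigma\ge ce^{\lambda\sigma}$. Otherwise $e^{\lambda\sigma}=o(1)$. This proves (b).

Finally, $z\le T/K+Ce^{\lambda\sigma}$. If $z\ge s\ge2T/K$, it follows that $|\bar u_z|=|\sigma|\le C(s)$. Since $D_q\bar u=D_qv$ is bounded, (c) follows.
\end{proof}

\begin{proposition}\label{prop:examples}
Let $k\ge2$ and $|\theta|<(k-1)\pi/2$. There is a uniformly bounded sequence of real-analytic solutions of $F(D^2u_j)=\theta$ on $\overline B_1\subset\R^{k+1}$ with jump at most $(a_+-a_-)/2$. Moreover, there are $z_j^\pm\to0$ such that
\begin{equation}\label{eq:traces}
u_j(te_1,z_j^\pm)\longrightarrow\frac{a_\pm}2t^2\qquad\text{for }0<t<1.
\end{equation}
\end{proposition}

\begin{proof}
For $k=2$ we have $a_\pm=\tan\theta\pm\sec\theta$. We use the entire solutions of \cite[Lemma 2.2]{FLW},
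\[
u_j=\frac{\tan\theta}2|q|^2+\frac{\sec\theta}2\big[(q_1^2-q_2^2)\cos2jz-2q_1q_2\sin2jz\big].
\]
They lie between $\frac12a_-|q|^2$ and $\frac12a_+|q|^2$, which gives the bound on the jump. They satisfy \eqref{eq:traces} with $z_j^+=0$ and $z_j^-=\pi/(2j)$.

Let $k\ge3$, and let $\mathcal L$ be the linearization of $F$ at the function $\bar u$ of Lemma~\ref{lem:approx}. Its coefficient matrix $(I+(D^2\bar u)^2)^{-1}$ has eigenvalues in $[K^{-N},1]$ and $C^{1/2}$ norm at most $K^N$. Let $\mathcal Gf$ solve $\mathcal L\mathcal Gf=f$ in $B_{3\rho}$ with zero boundary values. We claim that
\begin{equation}\label{eq:poly}
\|\mathcal Gf\|_{C^{2,1/2}(\overline B_{2\rho})}\le K^N\|f\|_{C^{1/2}(\overline B_{3\rho})}.
\end{equation}
The barrier $9\rho^2-|x|^2$ gives $|\mathcal Gf|\le K^N\sup|f|$. Around each point of $\overline B_{2\rho}$, make the linear change of variables that turns the frozen operator into the Laplacian. Then dilate a ball whose radius is a sufficiently negative power of $K$ to unit size. The new coefficients are $C^{1/2}$-close to the identity, so the interior Schauder estimate holds with a dimensional constant. Undoing these changes costs only a power of $K$. This proves \eqref{eq:poly}.

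All derivatives of $F$ are bounded, because $DF(X)=\operatorname{Re}(I+iX)^{-1}$. Hence
\[
\mathcal Q(f)=F(D^2\bar u+D^2f)-F(D^2\bar u)-\mathcal Lf
\]
satisfies
\[
\|\mathcal Q(f)-\mathcal Q(\tilde f)\|_{C^{1/2}}\le K^N\big(\|f\|+\|\tilde f\|\big)\|f-\tilde f\|
\]
for $\|f\|,\|\tilde f\|\le1$, where $\|\cdot\|$ is the norm of $C^{2,1/2}(\overline B_{2\rho})$. Let $\chi_0\in C_c^\infty(B_{2\rho})$ equal $1$ on $B_{3\rho/2}$, and let $c$ be the constant in Lemma~\ref{lem:approx}(a). For large $K$, the map
\[
f\longmapsto-\mathcal G\Big(\chi_0\big[F(D^2\bar u)-\theta+\mathcal Q(f)\big]\Big)
\]
is a contraction of $\{\|f\|\le e^{-cS/2}\}$ into itself. If $f$ is its fixed point, then $\hat u_K=\bar u+f$ solves $F(D^2\hat u_K)=\theta$ in $B_{3\rho/2}$. It is real analytic by Schauder theory and \cite{Morrey}, and it inherits (b) and (c) of Lemma~\ref{lem:approx}.

By (b), the functions $\hat u_K$ are uniformly bounded, and $\hat u_K(q,\pm T/K)\to\frac12a_\pm|q|^2$. Let $x,y\in B_\rho$ with $|x-y|\le\delta<s$. If both points lie in $\{|z|\le2s\}$, then (b) gives
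\[
|\hat u_K(x)-\hat u_K(y)|\le\frac{a_+-a_-}2\rho^2+C\delta+Cs^{1/2}+o(1).
\]
Otherwise the segment joining them lies in $\{|z|\ge s\}$, and (c) bounds the difference by $C(s)\delta$. Let $K\to\infty$, then $\delta\to0$, and then $s\to0$. We conclude that the functions $\rho^{-2}\hat u_K(\rho\,\cdot)$ have all the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(ii)}]
Replacing $u$ by $-u$, we may assume $\Theta\ge0$. Choose $k\in\mathcal I$ with $H_k=H$. For a large constant $\Lambda$, set
\[
\theta=\Theta-(n-1-k)\arctan\Lambda.
\]
As $\Lambda\to\infty$, we have $\theta\to(k-1)\pi/2-\eta$. This limit lies in $(-(k-1)\pi/2,(k-1)\pi/2)$ because $k\in\mathcal I$. Moreover, $a_+\to a_k$ and $a_-\to b_k$. Fix $\Lambda$ so large that $|\theta|<(k-1)\pi/2$ and $(a_+-a_-)/2\le H+\eps$. If $k=n-1$, which we may assume for $|\Theta|\le\pi/2$ by Lemma~\ref{lem:values}, then $(a_+-a_-)/2=H$.

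With $u_j$ from Proposition~\ref{prop:examples}, the functions
\[
u_j(x_1,\dots,x_{k+1})+\frac\Lambda2\sum_{i=k+2}^nx_i^2
\]
solve \eqref{eq:SL} on $\overline B_1\subset\R^n$. They are uniformly bounded, and their jump is at most $(a_+-a_-)/2$. Fix $r\in(0,1)$ and take $t=r/2$ in \eqref{eq:traces}. We obtain pairs of points in $B_r$ whose distance tends to zero, while the difference of the values tends to $(a_+-a_-)r^2/8>0$. This excludes a common modulus of continuity and forces every H\"older seminorm on $B_r$ to diverge.
\end{proof}

\section{Proof of Theorem \ref{thm:osc}}

We may assume $\Theta\ge0$. We use two results of Harvey--Lawson \cite{HL09}. The comparison principle holds for viscosity subsolutions and supersolutions of \eqref{eq:SL} on bounded domains. Also, each continuous function on $\partial B_1$ is the boundary value of a viscosity solution in $C(\overline B_1)$.

\begin{proposition}\label{prop:funnel}
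Let $k\in\mathcal I$ and $\eps>0$. Set $a=\max\{a_k,A\}+\eps$ and $b=b_k$. There is a sequence of continuous viscosity solutions $u_j$ of \eqref{eq:SL} in $B_1$, with no common modulus of continuity on any $B_r$, such that
\[
\frac{\min\{b,0\}}2-\eps\le u_j\le\frac a2+\eps.
\]
\end{proposition}

\begin{proof}
Write $x=(x',x'')\in\R^k\times\R^{n-k}$ and $s=|x''|$. Note that $a>b+\eps$ and
\begin{equation}\label{eq:angles}
k\arctan a+(n-k-2)\frac\pi2>\Theta=k\arctan b+(n-k)\frac\pi2.
\end{equation}
Define
\[
\underline u_j=\frac a2|x|^2+\gamma_j(s),\qquad\gamma_j(s)=\eps s-\frac{a-b}2e^{-js}.
\]
For $s>0$, the eigenvalues of $D^2\underline u_j$ are $a$ with multiplicity $k$, $a+\gamma_j'/s$ with multiplicity $n-k-1$, and $a+\gamma_j''$. Since $\gamma_j'\ge\eps$, the inequality in \eqref{eq:angles} gives $s_0>0$, independent of $j$, such that $F(D^2\underline u_j)\ge\Theta$ for $0<s\le s_0$. For $s\ge s_0$ and large $j$, we have $\gamma_j''\ge-\eps$. Then all eigenvalues are at least $A$, and again $F(D^2\underline u_j)\ge\Theta$. No smooth function touches $\underline u_j$ from above on $\{s=0\}$. Hence $\underline u_j$ is a subsolution for large $j$.

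Let $u_j$ be the solution with boundary values $\underline u_j$. On $\partial B_1$,
\[
\frac b2\le\underline u_j\le\min\Big\{\frac a2+\eps,\ \frac b2+C_js\Big\}.
\]
Constants are supersolutions, so $\underline u_j\le u_j\le a/2+\eps$ in $B_1$.

By \eqref{eq:angles}, the function $\frac b2|x'|^2+\Lambda s^2+\eps'$ is a supersolution for every $\Lambda$. Given $j$ and $\eps'>0$, it dominates the boundary values when $\Lambda$ is large. Letting $\eps'\to0$, we get
\[
u_j(x',0)\le\frac b2|x'|^2.
\]
On the other hand, $u_j\ge\underline u_j\ge\frac a2|x'|^2-o(1)$ where $s=j^{-1/2}$. Thus there is no common modulus of continuity on any $B_r$.

It remains to prove the lower bound. By \eqref{eq:angles}, we can fix $\Lambda>0$ so that
\[
Q=\frac{b+\eps}2|x'|^2+\Lambda s^2-\eps
\]
is a subsolution. Choose $s_1>0$ with $\Lambda s_1^2\le\eps/4$ and $|b|s_1^2\le\eps/2$. On $\partial B_1\cap\{s\le s_1\}$ we have $Q\le b/2\le u_j$. On $\{s\ge s_1\}$, for large $j$,
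\[
u_j\ge\underline u_j\ge\frac a2|x'|^2-\frac\eps2.
\]
This is the required bound in that region, and it also gives $u_j\ge Q$ on $\{s=s_1\}$. By comparison, $u_j\ge Q\ge\frac12\min\{b,0\}-\eps$ in $B_1\cap\{s<s_1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:osc}]
Proposition~\ref{prop:funnel} gives the upper bound in \eqref{eq:Mbounds} and the assertion about moduli of continuity. Theorem~\ref{thm:main}(i), with $\delta=1$, gives $\Mc\ge H$. Comparison with $\frac A2|x|^2$ shows that every solution satisfies $\max_{\partial B_r}u\ge u(0)+\frac A2r^2$ for $r<1$. Thus no solution has oscillation less than $A/2$, and $\Mc\ge A/2$.

In case (a), take $k=n-1$. Then
\[
a_k=\tan\frac{\Theta+\pi/2}{n-1}\ge A,\qquad b_k=\tan\frac{\Theta-\pi/2}{n-1}\le0.
\]
The upper bound is therefore at most $H_{n-1}$, which equals $H$ by Lemma~\ref{lem:values}.

For the other cases, set $\tau=2(\eta+\pi)/\pi=n-2\Theta/\pi$. Since $A=\cot\frac{\eta+\pi}n$, we have
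\[
a_k\le A\iff(n-k)\tau\ge2n,\qquad b_k\ge0\iff k\ge\tau.
\]
In case (b), $\frac{2n}{n-3}\le\tau\le n-3$. Take $k=\lceil\tau\rceil$, which lies in $\mathcal I$ and satisfies $3\le k\le n-3$. If $k=3$, then $(n-k)\tau\ge2n$. If $k\ge4$, then
\[
(n-k)\tau\ge(n-k)(k-1)\ge3(n-4)\ge2n.
\]
Thus $a_k\le A$ and $b_k\ge0$, and the upper bound equals $A/2$.

In case (c), take $k=2$. Then $b_2<0$, and $a_2\ge A$ because $\eta\le2\pi/(n-2)$. The upper bound is at most $H_2$, which equals $H=1/\sin\eta$ by Lemma~\ref{lem:values}.
\end{proof}

\end{document}
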